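\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\title[Quenched exponential mixing]{Quenched exponential mixing for random perturbations of partially hyperbolic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary: 37D30, 37A25; Secondary: 37C20, 60F05}
\keywords{Partial hyperbolicity, Pugh--Shub conjecture, exponential mixing, central limit theorem, random perturbation}

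\begin{document}

\begin{abstract}
We show that almost every small smooth perturbation of a volume-preserving partially hyperbolic diffeomorphism is exponentially mixing of all orders. It is therefore Bernoulli and satisfies the central limit theorem. The perturbation is drawn once and then iterated. The center may have any dimension, and neither bunching nor dynamical coherence is assumed. In particular, ergodicity is $C^r$-dense and $C^r$-generic among these diffeomorphisms for $2\le r\le\infty$, as the Pugh--Shub conjecture predicts. The proof involves a splitting into high and low frequencies resembling that used for random U(1) extensions of expanding maps.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $d$ with a smooth probability measure $m$. A diffeomorphism $f$ is \emph{partially hyperbolic} if there are a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$, with $E^s$ and $E^u$ nontrivial, and a Riemannian metric such that
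\[
|Df\,v^s|<|Df\,v^c|<|Df\,v^u|,\qquad |Df\,v^s|<1<|Df\,v^u|
\]
for all unit vectors $v^*\in E^*$ based at a common point. We write $\mathrm{PH}^r_m(M)$ for the space of $C^r$ partially hyperbolic diffeomorphisms preserving $m$. Our subject is the statistical behavior of a typical element of this space.

Pugh and Shub \cite{PS} conjectured that stably ergodic diffeomorphisms are dense in $\mathrm{PH}^r_m(M)$ for $r\ge2$. Burns and Wilkinson \cite{BW} proved that accessibility implies ergodicity under center bunching. Rodriguez Hertz, Rodriguez Hertz and Ures \cite{HHU} proved the conjecture when $\dim E^c=1$. For a general center, Dolgopyat and Wilkinson \cite{DW} obtained density of stable accessibility, and Avila, Crovisier and Wilkinson \cite{ACW} density of stable ergodicity, both in the $C^1$ topology. In the $C^r$ topology the closest result is due to Leguil and Zhang \cite{LZ}. They used random perturbations to show that stable ergodicity is prevalent under dynamical coherence, bunching and pinching assumptions. See \cite{FU} for a recent account. To our knowledge, it has remained open whether ergodicity itself is $C^r$-dense in $\mathrm{PH}^r_m(M)$.

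Rates of mixing are known only in special classes. Examples are mostly contracting diffeomorphisms \cite{D00}, compact group extensions \cite{D02}, and, by recent work of Tsujii and Zhang \cite{TZ}, perturbations of time-one maps of generic volume-preserving Anosov flows in dimension three.

Chung, Nakano and Wittsten \cite{CNW}, building on \cite{NW}, proved quenched limit theorems for random U(1) extensions of expanding maps. They deal with the neutral direction by separating frequencies. The high Fourier modes contract uniformly under a generic condition, the finitely many low modes are handled by a non-degeneracy and perturbation argument, and an abstract theorem turns the resulting gap into limit laws. Our argument for arbitrary partially hyperbolic diffeomorphisms also separates high and low frequencies. It answers the density question above, with an exponential rate of mixing.

There are two obstacles. The dynamics no longer preserves Fourier modes, and the holonomies along the center need not be differentiable, so the transversality condition of \cite{CNW} is not available. We obtain the high-frequency estimate from the randomness itself. We compare the iterates of a single random diffeomorphism with compositions in which part of the randomness is drawn afresh at selected times.

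\subsection{Random perturbations of partially hyperbolic diffeomorphisms}\label{ss:model}

Fix $f_0\in\mathrm{PH}^2_m(M)$ and a smooth metric as above for which the splitting is nearly orthogonal. Fix also a finite atlas in whose charts $m$ is Lebesgue measure. Let $\ell_0$ be large. For each \emph{level} $\ell\ge\ell_0$ put
\[
\delta_\ell=2^{-\ell},\qquad \eta_\ell=e^{-\ell^2},
\]
and let $Z_\ell$ be a maximal $\delta_\ell$-separated subset of $M$.

For $z\in Z_\ell$ choose a chart containing $B(z,4\delta_\ell)$. For $v$ in the closed unit ball of $\R^d$, take a divergence-free vector field, linear in $v$, which is supported in $B(z,3\delta_\ell)$, equals the constant $\eta_\ell v$ on $B(z,2\delta_\ell)$, and has $C^j$ norm at most $C_j\eta_\ell\delta_\ell^{-j}$. To construct it, contract the constant field with the volume form and cut off a linear primitive of the result. Let $g_{\ell,z,v}$ be its time-one map.

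Let $\chi$ be a smooth probability density supported in the unit ball and positive on $\{|v|\le1/2\}$. Let $\omega=(\omega_{\ell,z})$ be a family of independent vectors with density $\chi$, and let $\P$ be its law. Let $g_\ell$ be the composition of the maps $g_{\ell,z,\omega_{\ell,z}}$, $z\in Z_\ell$, in some fixed order. We set
\begin{equation}\label{eq:model}
f_\omega=f_0\circ g_\omega,\qquad g_\omega=\lim_{\ell\to\infty}g_{\ell_0}\circ g_{\ell_0+1}\circ\dots\circ g_\ell .
\end{equation}
Since $\sum_\ell\eta_\ell\delta_\ell^{-j}<\infty$ for every $j$, the limit is a $C^\infty$ volume-preserving diffeomorphism. As $\ell_0\to\infty$ it tends to the identity in $C^\infty$, uniformly in $\omega$.

\begin{mainthm}[Exponential mixing]\label{thm:A}
Let $f_0\in\mathrm{PH}^2_m(M)$ and let $\ell_0$ be sufficiently large. For $\P$-almost every $\omega$, the map $f=f_\omega$ has the following property. For all $q\ge2$ and $\alpha\in(0,1]$ there are $C,\beta>0$ such that
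\begin{equation}\label{eq:mix}
\Big|\int\prod_{i=1}^q u_i\circ f^{n_i}\,dm-\prod_{i=1}^q\int u_i\,dm\Big|
\le Ce^{-\beta\min_i(n_{i+1}-n_i)}\prod_{i=1}^q\norm{u_i}_{C^\alpha}
\end{equation}
for all $u_i\in C^\alpha(M)$ and all integers $n_1<\dots<n_q$.
\end{mainthm}

\begin{mainthm}[Central limit theorem and Bernoulli property]\label{thm:B}
In the setting of Theorem \ref{thm:A}, for $\P$-almost every $\omega$ the system $(f_\omega,m)$ is Bernoulli. Moreover, for every real H\"older function $u$ with $\int u\,dm=0$, the law of $n^{-1/2}\sum_{j<n}u\circ f_\omega^j$ under $m$ converges to the centered normal law of variance $\sum_{j\in\mathbb Z}\int u\cdot u\circ f_\omega^j\,dm\ge0$.
\end{mainthm}

\begin{mainthm}[Density of ergodicity]\label{thm:C}
Let $r\in\{2,3,\dots,\infty\}$. The diffeomorphisms satisfying the conclusions of Theorems \ref{thm:A} and \ref{thm:B} are $C^r$-dense in $\mathrm{PH}^r_m(M)$. The weakly mixing ones form a dense $G_\delta$ set. Both statements also hold among partially hyperbolic symplectomorphisms.
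\end{mainthm}

\begin{rmk}
We do not prove that these sets have interior. Thus Theorem \ref{thm:C} gives the density of ergodicity, but not the density of \emph{stable} ergodicity required by the full Pugh--Shub conjecture. The constants in \eqref{eq:mix} depend on $\omega$.
\end{rmk}

Section \ref{sec:abstract} introduces three conditions on a volume-preserving diffeomorphism and states that they imply \eqref{eq:mix}. In Section \ref{sec:verify} we check that $f_\omega$ satisfies them almost surely. The abstract theorems are proved in Section \ref{sec:proofs}, and Appendix \ref{app} contains a recurrence estimate.

\section{Decay of correlations for abstract volume-preserving systems}\label{sec:abstract}

\subsection{The abstract setting}

Let $f$ be a $C^1$ diffeomorphism preserving $m$, and put $Uu=u\circ f$. Norms and inner products without a subscript refer to $L^2(m)$.

We need a family of smoothing operators. Take smooth divergence-free fields $X_1,\dots,X_n$ spanning $TM$, and a small $\varepsilon_0>0$. For an integer $s\ge1$, let $R_su$ be the average of $u\circ e^{t_1X_1}\circ\dots\circ e^{t_nX_n}$, where $\varepsilon_0^{-1}e^{s}(t_1,\dots,t_n)$ has a fixed smooth density supported in the unit ball. Put
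\[
P_s=R_s^*R_s,\qquad Q_s=1-P_s^2 .
\]
The map from $(t_i)$ to the image of a given point is a submersion near $0$. This gives the following properties.
\begin{itemize}
\item[(P1)] $0\le P_s\le1$. Both $P_s$ and $P_s^2$ are averages of operators $U_hu=u\circ h$, where $h$ preserves $m$ and is $O(\varepsilon_0e^{-s})$-close to the identity in $C^2$.
\item[(P2)] $P_s$ and $P_s^2$ have smooth kernels supported in $\{d(x,y)\le C\varepsilon_0e^{-s}\}$, with $j$-th derivatives $O(e^{(d+j)s})$. In particular they are compact.
\item[(P3)] $\norm{Q_su}\le Ce^{-s}\norm u_{H^1}$.
\end{itemize}
Thus $Q_s$ selects the frequencies above $e^s$.

\begin{dfn}[High-frequency condition]
The map $f$ satisfies (HF) if there are $c>0$ and integers $L,s_0\ge1$ such that
\[
\norm{P_{s_1}U^tQ_sU^{t'}P_{s_2}}\le e^{-cs}
\]
whenever $s\ge s_0$, $t\ge L\max(s,s_1)$ and $t'\ge L\max(s,s_2)$.
\end{dfn}

Given functions $u_1,\dots,u_q$, times $n_1<\dots<n_q$ and an index $1\le p<q$, write
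\begin{equation}\label{eq:FG}
F=\prod_{i\le p}u_i\circ f^{n_i},\qquad G=\prod_{i>p}u_i\circ f^{n_i}.
\end{equation}

\begin{dfn}[Multilinear high-frequency condition]
The map $f$ satisfies (MF) if there is an integer $b\ge1$ with the following property. For all $q$ and $K$ there are $C,c>0$ such that
\[
|\ip{F}{U^{n_p}Q_sU^{-n_p}G}|\le Ce^{-cs}\prod_i\norm{u_i}_{C^b}
\]
whenever $n_{p+1}-n_p\ge s$ and $n_q-n_1\le Ks$.
\end{dfn}

At low frequencies a qualitative assumption is enough.

\begin{dfn}[Weak mixing condition]
The map $f$ satisfies (WM) if every eigenfunction of $U$ in $L^2(m)$ is constant.
\end{dfn}

\subsection{Mixing theorems}\begin{thm}[Exponential decay of correlations]\label{thm:two}
If $f$ satisfies $\mathrm{(HF)}$ and $\mathrm{(WM)}$, then \eqref{eq:mix} holds for $q=2$.
\end{thm}

\begin{thm}[Mixing of all orders]\label{thm:all}
If $f$ also satisfies $\mathrm{(MF)}$, then \eqref{eq:mix} holds for every $q$.
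\end{thm}

\subsection{The resampling method}

Let $N$ be the average of $U$ over all variables of one level $\ell$. This operator is smoothing, so near $Q_s$ we may replace $U$ by $U-N$ at many separate times. If an orbit does not come back to the cell it occupies at such a time, the corresponding factor has mean zero in variables that nothing else depends on. A function smoothed in the distant past is spread over many cells along the unstable direction. One smoothed in the distant future is spread along the stable direction. Both variances in the matrix Khintchine inequality are therefore small, and (HF) follows. The behavior of $Df$ on $E^c$ plays no role.

Several of the tools are borrowed. Random perturbations were used to obtain typical properties of partially hyperbolic maps in \cite{Ts,LZ}, and random roof functions in \cite{Go}. We decouple by a random coloring in the spirit of \cite{AYZ,dlPG}, and we iterate the Khintchine inequality as Haagerup and Pisier do \cite{HP}. The proof of Theorem \ref{thm:two} is a renewal argument. It was suggested by the Nevai--Totik theorem \cite{NT} on exponentially decaying partial autocorrelations.

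\subsection{Application to partially hyperbolic diffeomorphisms}

\begin{thm}\label{thm:v}
Let $f_0\in\mathrm{PH}^2_m(M)$. If $\varepsilon_0$ is small and $\ell_0$ is large, then $f_\omega$ satisfies $\mathrm{(HF)}$, $\mathrm{(MF)}$ and $\mathrm{(WM)}$ for $\P$-almost every $\omega$.
\end{thm}

\begin{proof}[Proof of Theorems \ref{thm:A}--\ref{thm:C}]
Theorem \ref{thm:A} follows from Theorems \ref{thm:all} and \ref{thm:v}.

Theorem \ref{thm:B} then follows from two known results. A $C^{1+\alpha}$ diffeomorphism which preserves a smooth measure and satisfies \eqref{eq:mix} for $q=2$ is Bernoulli \cite{DKRH}. The validity of \eqref{eq:mix} for all $q$ implies the central limit theorem with the stated variance \cite{BG}.

If $f_0$ is $C^r$, then $f_\omega\to f_0$ in $C^r$ as $\ell_0\to\infty$. This gives the density in Theorem \ref{thm:C}. Weak mixing is a $G_\delta$ condition already for the weak topology on measure-preserving maps. In the symplectic case, use Darboux charts and let $g_{\ell,z,v}$ be generated by a cut-off linear Hamiltonian. These fields have the properties listed in Subsection \ref{ss:model}, and no others are used.
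\end{proof}

\section{Hypothesis verification}\label{sec:verify}

This section proves Theorem \ref{thm:v}.

\subsection*{Notation}
Fix a small $C^2$ neighborhood $\mathcal U$ of $f_0$ among the diffeomorphisms preserving $m$. Let $\Lambda\ge2$ bound $\norm{Dg^{\pm1}}$ for $g\in\mathcal U$. We take $\ell_0$ so large and $\varepsilon_0$ so small that $f_\omega$ and $h\circ f_\omega$ lie in $\mathcal U$ for all $\omega$ and all $h$ in (P1). When the level is understood we write $\delta=\delta_\ell$ and $\eta=\eta_\ell$. The letters $C,c$ denote positive constants that may change from line to line.

\subsection{Preliminaries}

The factors in \eqref{eq:model} that act before $g_{\ell,z,\omega_{\ell,z}}$ have level at least $\ell$. Together they move points by less than $\delta/10$. This has two consequences.
\begin{itemize}
\item[(R1)] The point $f_\omega(x)$ does not depend on the coordinates $\omega_{\ell,z}$ with $d(x,z)>4\delta$.
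\item[(R2)] If $d(x,z)\le3\delta/2$, then $f_\omega(x)=\Psi(\Phi(x)+\eta\,\omega_{\ell,z})$, with addition in the chart of $z$. Here $\Phi,\Psi$ preserve $m$, are uniformly bi-Lipschitz, and do not depend on $\omega_{\ell,z}$.
\end{itemize}

\begin{lem}\label{lem:N}
Let $Nu$ be the average of $u\circ f_\omega$ over the coordinates of level $\ell$, the others being fixed. For large $\ell$ we have $\norm{Nu}_{H^1}\le\eta^{-2}\norm u$.
\end{lem}

\begin{proof}
On $B(z,3\delta/2)$, average first over $\omega_{\ell,z}$. By (R2) the result is
\[
x\mapsto\eta^{-d}\int u(\Psi y)\,\chi\big((y-\Phi x)/\eta\big)\,dy ,
\]
whose $H^1$ norm on this ball is at most $C\eta^{-1}\norm u$. Now average over the remaining coordinates and sum over the $O(\delta^{-d})$ balls.
\end{proof}

In the proof of (HF), partial hyperbolicity enters only through the next lemma. A \emph{$u$-disc} is an immersed disc of dimension $\dim E^u$, tangent to a fixed narrow cone field around $E^u$, whose tangent spaces satisfy a fixed H\"older bound. We write $|\cdot|$ for its volume. Details and the proof are in Appendix \ref{app}.

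\begin{lem}\label{lem:thin}
There are $C,L_0\ge1$ and an arbitrarily small $\rho_0>0$ with the following property. Let $h_1,h_2,\ldots\in\mathcal U$ and write $x_n=h_n\circ\dots\circ h_1(x)$. Let $\delta\le1/2$. Let $0<\tau_1<\dots<\tau_k$ satisfy $\tau_{j+1}-\tau_j\ge L_0\log(1/\delta)$. For each $j$, let $y_j(x)$ be either a constant point of $M$ or the point $x_{i_j}$, for some fixed $i_j<\tau_j$. Put
\[
E=\{x: d(x_{\tau_j},y_j(x))\le12\delta\text{ for }1\le j\le k\}.
\]
\begin{enumerate}
\item[(a)] If $D$ is a $u$-disc and $D'\subset D$ has distance at least $10\rho_0$ from $\partial D$, then $|E\cap D'|\le(C\delta)^k|D|$.
\item[(b)] If $\tau_1\ge L_0s$, then $\norm{1_EP_su}^2\le(C\delta)^k\norm u^2$ for all $u$.
\end{enumerate}
Statement {\rm(b)} also holds for sequences with $h_i^{-1}\in\mathcal U$.
\end{lem}

We use two facts about random matrices. Let $\epsilon_i$ be independent uniform signs. If $X_i$ are independent and centered, then symmetrization gives
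\begin{equation}\label{eq:symm}
\E\Big\|\sum X_i\Big\|\le2\,\E\Big\|\sum\epsilon_iX_i\Big\| .
\end{equation}
If $X_i$ are fixed $d_1\times d_2$ matrices, then \cite[Theorem 4.1.1]{Tr} gives
\begin{equation}\label{eq:khin}
\E\Big\|\sum\epsilon_iX_i\Big\|\le\sqrt{2\log(d_1+d_2)}\,\big(\norm{X_{\rm row}}+\norm{X_{\rm col}}\big).
\end{equation}
Here $X_{\rm row}$ and $X_{\rm col}$ are the block row and the block column formed by the $X_i$.

\subsection{Conditions (HF) and (MF)}

In this subsection $Uu=u\circ f_\omega$.

\begin{prop}\label{prop:main}
There is $c>0$ such that for every $K$ and all sufficiently large $s$,
\begin{equation}\label{eq:main}
\E\norm{P_{s_1}U^tQ_sU^{t'}P_{s_2}}\le e^{-cs}
\end{equation}
whenever $s+L_0s_1\le t\le Ks$ and $s+L_0s_2\le t'\le Ks$. The bound remains true if multiplications by non-random functions bounded by $1$ are inserted between the factors, provided that $Q_s$ is still followed directly by $U^s$.
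\end{prop}

\begin{proof}
Put $T=t+t'$, and choose the level $\ell$ with $\delta\le T^{-100}<2\delta$. Then $\eta^{-1}=e^{O((\log T)^2)}$. Let
\[
\kappa=\lceil L_0\log(1/\delta)\rceil,\qquad k=\Big\lfloor\frac{s}{2\kappa\log(2\Lambda)}\Big\rfloor .
\]
Then $k\kappa\le s$ and $T^{-k}\le e^{-cs}$, with $c$ independent of $K$.

\emph{Step 1: inserting the noise.} Put $B=(U-N)U^{\kappa-1}$. Then
\[
U^{k\kappa}-B^k=\sum_{j=1}^kU^{(j-1)\kappa}NU^{\kappa-1}B^{k-j}.
\]
By Lemma \ref{lem:N}, this operator maps $L^2$ to $H^1$ with norm at most $k(2\Lambda)^{k\kappa}\eta^{-2}$. So (P3) gives $\norm{Q_s(U^{k\kappa}-B^k)}\le e^{-s/3}$.

Let $\Pi$ be the spectral projection of a fixed Laplacian, self-adjoint on $L^2(m)$, onto the eigenvalues at most $e^{4T}$. Its rank is at most $e^{CT}$, and $\norm{(1-\Pi)P_{s_i}}\le Ce^{-T}$ by (P2). By (P1), $Q_s$ is an average of operators $1-U_h$. It therefore suffices to prove
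\begin{equation}\label{eq:goal}
\E\norm{\mathcal K}\le T^{-k},\qquad \mathcal K=\Pi P_{s_1}U^tU_hB^kU^{t'-k\kappa}P_{s_2}\Pi ,
\end{equation}
for each fixed $h$ which is the identity or is as in (P1).

\emph{Step 2: paths.} Put $\tau_j=t+(j-1)\kappa$ for $1\le j\le k$. Let $\omega^1,\dots,\omega^k$ be obtained from $\omega$ by resampling level $\ell$, independently of each other. For $S\subset\{1,\dots,k\}$ and $x_0\in M$, define a path $\mathbf x=(x_0,\dots,x_T)$ by $x_{i+1}=f_\omega(x_i)$, with the exceptions
\[
x_t=h(f_\omega(x_{t-1})),\qquad x_{\tau_j+1}=f_{\omega^j}(x_{\tau_j})\quad(j\in S).
\]
For a bounded measurable function $w$ on $M^{T+1}$, define $\mathcal K[w]$ on the range of $\Pi$ by
\begin{equation}\label{eq:paths}
\ip u{\mathcal K[w]v}=\sum_S(-1)^{|S|}\,\E_{\omega^1,\dots,\omega^k}\int w(\mathbf x)\,\overline{P_{s_1}u(x_0)}\,P_{s_2}v(x_T)\,dm(x_0).
\end{equation}
Then $\mathcal K=\mathcal K[1]$. Inserted multipliers only multiply each weight below by a fixed function bounded by $1$, so we omit them.

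For fixed $S$, $\omega$ and $\omega^j$, the path is generated by a sequence of maps in $\mathcal U$. In particular $x_T$ has law $m$. Also $\tau_j\ge L_0s_1$ and $T-\tau_j\ge L_0s_2$. Hence Lemma \ref{lem:thin}(b) applies to any subfamily of the times $\tau_j$, both forward from $x_0$ and backward from $x_T$.

Call $j$ \emph{fresh} for $\mathbf x$ if $d(x_{\tau_j},x_i)>12\delta$ for all $i\ne\tau_j$. Let $w_J$ be the indicator of the paths whose set of fresh indices is $J$.

Suppose that fewer than $k/2$ indices are fresh. Then at least $k/4$ of the points $x_{\tau_j}$ are $12\delta$-close to an earlier point of the path, or at least $k/4$ are $12\delta$-close to a later one. There are at most $(2T)^k$ ways to choose these indices and the corresponding times. Apply the Cauchy--Schwarz inequality in \eqref{eq:paths}, and then Lemma \ref{lem:thin}(b), forward in the first case and backward in the second. This yields
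\begin{equation}\label{eq:stale}
\Big\|\sum_{|J|<k/2}\mathcal K[w_J]\Big\|\le 2^{k+1}(2T)^{k/2}(C\delta)^{k/8}\le T^{-2k}.
\end{equation}

\emph{Step 3: decoupling.} Fix $J$ with $|J|\ge k/2$. Let $z(x)$ be a measurably chosen point of $Z_\ell$ within distance $\delta$ of $x$. Color the points of $Z_\ell$ independently: each receives the color $j\in J$ with probability $T^{-2}$, and otherwise stays uncolored. Call a path \emph{compatible} with the coloring if
\begin{itemize}
\item $z(x_{\tau_j})$ has color $j$ for every $j\in J$, and
\item the pairs $(\tau_j,z(x_{\tau_j}))$, $j\in J$, are the only pairs $(i,z)$ with $z$ colored and $d(x_i,z)\le11\delta$.
\end{itemize}
At most $CT$ points of $Z_\ell$ lie within $11\delta$ of a given path. If $w_J(\mathbf x)=1$, freshness shows that $\mathbf x$ is compatible with probability
\[
p(\mathbf x)\ge T^{-2|J|}(1-kT^{-2})^{CT}\ge cT^{-2|J|}.
\]
So $w_J$ is the average, over colorings, of the weights
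\[
w=w_J\,1_{\rm compatible}/p,\qquad \sup|w|\le CT^{2|J|}.
\]
We fix a coloring and estimate $\E\norm{\mathcal K[w]}$.

Let $Z^j$ be the set of points of color $j$ with no other colored point at distance at most $10\delta$. A compatible path has $z(x_{\tau_j})\in Z^j$. For $z\in\bigcup_jZ^j$ put
\[
\xi_z=(\omega_{\ell,z'})_{d(z,z')\le5\delta}.
\]
These groups of coordinates are disjoint, hence independent. We condition on all other coordinates of $\omega$. For $\mathbf z=(z_j)\in\prod_{j\in J}Z^j$ let
\[
X_{\mathbf z}=\mathcal K\Big[w\prod_{j\in J}1_{\{z(x_{\tau_j})=z_j\}}\Big],\qquad\text{so that}\quad\mathcal K[w]=\sum_{\mathbf z}X_{\mathbf z}.
\]

We claim that $X_{\mathbf z}$ depends only on the groups $\xi_{z_j}$, $j\in J$, and is centered in each of them. Consider a path on which the weight defining $X_{\mathbf z}$ is nonzero. At a time $i\notin\{\tau_j:j\in J\}$, the point $x_i$ is farther than $11\delta$ from all colored points. By (R1), the step from $x_i$ involves none of the groups. We may thus set all groups equal to zero in these steps. This does not change the integrand of \eqref{eq:paths}: if either the old or the new path has nonzero weight, then the two coincide, by induction on time.

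At a time $\tau_j$ with $j\in J$ we have $d(x_{\tau_j},z_j)\le\delta$. By (R1), the step from $x_{\tau_j}$ involves level $\ell$ only through $\xi_{z_j}$ if $j\notin S$, and only through an independent copy of $\xi_{z_j}$ if $j\in S$. Summing over $S$ with signs, we find
\[
X_{\mathbf z}=\prod_{j\in J}(1-\E_{\xi_{z_j}})\,Y_{\mathbf z}
\]
for a matrix-valued function $Y_{\mathbf z}$ of $(\xi_{z_j})_{j\in J}$. This proves the claim.

\emph{Step 4: the Khintchine inequality.} By the claim, \eqref{eq:symm} applies to one color at a time and gives
\[
\E\norm{\mathcal K[w]}\le2^{|J|}\,\E\Big\|\sum_{\mathbf z}\Big(\prod_{j\in J}\epsilon_{z_j}\Big)X_{\mathbf z}\Big\| .
\]
Now fix $\omega$ and apply \eqref{eq:khin} to one color at a time. Each application turns one index $z_j$ into a row or a column index. All matrices that occur have size at most $e^{CT}(\#Z_\ell)^k\le e^{CT}$. For $I\subset J$ and $I'=J\setminus I$, let $X^I$ be the block matrix with rows indexed by $\mathbf z_I$, columns indexed by $\mathbf z_{I'}$, and entries $X_{\mathbf z}$. We obtain
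\begin{equation}\label{eq:flat}
\E\norm{\mathcal K[w]}\le(C\sqrt T)^{|J|}\sum_{I\subset J}\E\norm{X^I}.
\end{equation}

To bound $\norm{X^I}$, take families $(u_{\mathbf z_I})$ and $(v_{\mathbf z_{I'}})$, each of total norm one. Fix $S$ and $\omega^1,\dots,\omega^k$. Each path contributes to at most one $\mathbf z$. By the Cauchy--Schwarz inequality, the corresponding part of $\sum_{\mathbf z}\ip{u_{\mathbf z_I}}{X_{\mathbf z}v_{\mathbf z_{I'}}}$ is at most $\sup|w|$ times
\[
\Big(\sum_{\mathbf z_I}\int_{E(\mathbf z_I)}|P_{s_1}u_{\mathbf z_I}(x_0)|^2dm\Big)^{1/2}
\Big(\sum_{\mathbf z_{I'}}\int_{E(\mathbf z_{I'})}|P_{s_2}v_{\mathbf z_{I'}}(x_T)|^2dm\Big)^{1/2}.
\]
Here $E(\mathbf z_I)=\{x_0:d(x_{\tau_j},z_j)\le\delta\text{ for all }j\in I\}$. Lemma \ref{lem:thin}(b), applied forward, bounds the first factor by $(C\delta)^{|I|/2}$. Applied backward, it bounds the second by $(C\delta)^{|I'|/2}$. Hence
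\[
\norm{X^I}\le C2^kT^{2|J|}(C\delta)^{|J|/2}.
\]
Since $\delta\le T^{-100}$ and $|J|\ge k/2$, \eqref{eq:flat} gives $\E\norm{\mathcal K[w]}\le T^{-3k}$. Average over colorings, sum over $J$, and add \eqref{eq:stale}. This proves \eqref{eq:goal}.
\end{proof}

\begin{prop}\label{prop:HF}
Almost surely $f_\omega$ satisfies $\mathrm{(HF)}$ and $\mathrm{(MF)}$. The constants $L$ and $c$ in $\mathrm{(HF)}$ can be chosen independent of $\omega$.
\end{prop}

\begin{proof}
We may assume that $L_0$ is an integer. Put $L=4L_0$ and $K=8L$. For each $s$, there are only polynomially many parameters $(t,t',s_1,s_2)$ in Proposition \ref{prop:main}. By Markov's inequality and the Borel--Cantelli lemma, almost surely the norm in \eqref{eq:main} is at most $e^{-cs/2}$ for all of them, once $s$ is large. Fix such an $\omega$ and a large $s$. We must remove the upper bound on $t$ and $t'$.

For $t,t'\ge Ls$, let $a(t,t')$ be the supremum of $\norm{P_{s_1}U^tQ_sU^{t'}P_{s_2}}$ over $s_1\le t/L$ and $s_2\le t'/L$. If $t,t'\le Ks$, then $a(t,t')\le e^{-cs/2}$. Suppose that $t\ge t'$ and $t>Ks$. Put $t_1=\lfloor t/2\rfloor$ and $\sigma=\lfloor t_1/L\rfloor\ge s$. Then
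\begin{align*}
P_{s_1}U^tQ_sU^{t'}P_{s_2}={}&P_{s_1}U^{t-t_1}P_\sigma\,\big(P_\sigma U^{t_1}Q_sU^{t'}P_{s_2}\big)\\
&+\big(P_{s_1}U^{t-t_1}Q_\sigma U^{t_1+t'}P_{s_2}\big)\\
&-\big(P_{s_1}U^{t-t_1}Q_\sigma U^{t_1}P_s\big)P_sU^{t'}P_{s_2}.
\end{align*}
The last two bracketed operators satisfy the restrictions of Proposition \ref{prop:main} with $\sigma$ in place of $s$. Thus
\[
a(t,t')\le a(t_1,t')+2e^{-c\sigma/2}.
\]
The symmetric inequality holds if $t'\ge t$ and $t'>Ks$. Halve the larger time repeatedly until both are at most $Ks$. Each value of $\sigma$ occurs at most twice, so $a(t,t')\le Ce^{-cs/2}$. This gives (HF) with exponent $c/3$.

For (MF), note that $P_11=1$ and that, for every $t_0$,
\begin{multline*}
\ip{F}{U^{n_p}Q_sU^{-n_p}G}\\
=\ip{1}{P_1U^{t_0}\bar u_1U^{n_2-n_1}\cdots\bar u_p\,Q_sU^{n_{p+1}-n_p}u_{p+1}\cdots u_qU^{t_0}P_11}.
\end{multline*}
Take $t_0=s+L_0$. For fixed $u_i$ bounded by $1$, Proposition \ref{prop:main} shows that the expected modulus of this quantity is at most $e^{-cs}$.

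Let $e_n$ be the eigenfunctions of the Laplacian, normalized by $\sup|e_n|=1$. If $b$ is large, every $u\in C^b$ is a series $\sum_n\hat u_ne_n$ with $|\hat u_n|\le Cn^{-2}\norm u_{C^b}$. By multilinearity, the supremum over all $u_i$ in the unit ball of $C^b$ has expectation at most $C_qe^{-cs}$. Up to translation there are polynomially many choices of the $n_i$. The Borel--Cantelli lemma now gives (MF).
\end{proof}

\subsection{Condition (WM)}

We first show that (HF) leaves only one obstruction to weak mixing, namely a finite invariant partition. We then show that such a partition does not survive the resampling of a sparse set of coordinates.

For a measurable set $W$, put
\[
\partial_s(W)=\ip{1_W}{(1-P_s)1_W}=\tfrac12\,\E_h\,m(W\triangle h^{-1}W),
\]
where $\E_h$ is the average representing $P_s$ in (P1). Then $\norm{1_W-P_s1_W}^2\le\partial_s(W)$. If $W$ is a Boolean combination of sets $W_i$, then $\partial_s(W)\le\sum_i\partial_s(W_i)$.

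\begin{lem}\label{lem:finite}
Suppose that $f$ satisfies $\mathrm{(HF)}$ with constants $L,c,s_0$.
\begin{enumerate}
\item[(a)] If $f$ is not weakly mixing, there are a non-constant $\varphi:M\to\{1,\dots,q\}$ and a permutation $\pi$ with $\varphi\circ f=\pi\circ\varphi$ almost everywhere.
\item[(b)] Each level set $A$ of any such $\varphi$ satisfies $\partial_s(A)\le e^{-cs}$ for $s\ge s_0$.
\item[(c)] If $s_0\le\sigma\le s$ and $t\ge Ls$, then every measurable $W$ satisfies
\[
m(f^tW\cap f^{-t}W)\le2\,\partial_s(W)^{1/2}+e^{-c\sigma}m(W)+Ce^{d\sigma}m(W)^2 .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $u$ be a finite sum of eigenfunctions. Its orbit under $U$ is precompact. Hence $U^{-t}P_\sigma U^{t}u\to u$ as $\sigma\to\infty$, uniformly in $t\in\mathbb Z$. For $s\ge s_0$ and large $t$, (HF) gives
\[
|\ip{U^{-t}P_\sigma U^tu}{Q_sU^tP_\sigma U^{-t}u}|\le e^{-cs}\norm u^2 .
\]
In the limit, $\ip u{Q_su}\le e^{-cs}\norm u^2$. Since $1-P_s\le Q_s$, this proves (b).

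The same inequality shows that the compact operator $P_{s_0}$ is bounded below on the closed span of the eigenfunctions. That span is therefore finite-dimensional. It is the $L^2$ space of an invariant $\sigma$-algebra, which must then have finitely many atoms permuted by $f$. This proves (a).

For (c), replacing $1_W$ by $P_s1_W$ twice in $\ip{U^{-t}1_W}{U^t1_W}$ costs at most $2\partial_s(W)^{1/2}$. Now insert $1=Q_\sigma+P_\sigma^2$. Use (HF) for the first term and the kernel bound (P2) for the second.
\end{proof}

Let $L,c$ be as in Proposition \ref{prop:HF}. Fix $s_0$, $q$, a permutation $\pi$, a small $\varepsilon>0$, and a measurable $\varphi_*:M\to\{1,\dots,q\}$ with $\varepsilon<m(\varphi_*=1)<1-\varepsilon$. Let $\mathcal E$ be the set of $\omega$ for which $f_\omega$ satisfies (HF) with these constants and there is $\varphi:M\to\{1,\dots,q\}$ with
\begin{equation}\label{eq:E}
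\varphi\circ f_\omega=\pi\circ\varphi,\qquad m(\varphi\ne\varphi_*)\le\varepsilon .
\end{equation}
By Lemma \ref{lem:finite}(b), these functions $\varphi$ form a precompact subset of $L^2$. So $\mathcal E$ is closed in the product topology.

By Lemma \ref{lem:finite}(a) and separability, countably many sets $\mathcal E$ cover almost all $\omega$ for which (WM) fails. In this cover $\varepsilon$ may be taken as small as we like in terms of $s_0$. It remains to prove that $\P(\mathcal E)=0$.

Suppose that $\omega,\omega'\in\mathcal E$ differ only in coordinates $(\ell,z)$ with $z$ in a set $S\subset Z_\ell$. Write $f=f_\omega$ and $f'=f_{\omega'}$, and let $\varphi,\varphi'$ be as in \eqref{eq:E}. Let $O$ be the union of the closed balls of radius $4\delta$ around the points of $S$. By (R1), $f=f'$ outside $O$. Put
\[
W_\tau=\{x:\varphi(x)\ne\varphi'(x)\text{ and }f^jx\notin O\text{ for }|j|\le\tau\}.
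\]
The two partitions agree very accurately on long excursions away from $O$.

\begin{lem}\label{lem:rigid}
Let $\varepsilon$ be small. For every large $\ell$ there is an integer $\tau=\tau(\ell)\le\ell^{C}$ such that $m(W_\tau)\le e^{-\ell^3}$ for all $\omega,\omega',S$ as above.
\end{lem}

\begin{proof}
The set $W_\tau$ is a Boolean combination of the level sets of $\varphi$ and $\varphi'$ and of the images of $O(\delta^{-d})$ balls under $f^j$, $|j|\le\tau$. By Lemma \ref{lem:finite}(b),
\[
\partial_s(W_\tau)\le2qe^{-cs}+C\tau\delta^{-d}\Lambda^\tau e^{-s}.
\]
If $\tau\ge\ell$ and $s=C_1\tau$ for a large integer $C_1$, this is at most $e^{-2\tau}$.

For $x\notin O$, we have $\varphi(x)=\varphi'(x)$ if and only if $\varphi(fx)=\varphi'(fx)$. Hence
\[
W_{\tau+t}\subset f^tW_\tau\cap f^{-t}W_\tau .
\]
Put $K=1+LC_1$. Suppose that $m(W_\tau)\le e^{-a}$, where $\tau\ge\ell$ and $2ds_0\le a\le\tau/2$. Lemma \ref{lem:finite}(c), with $t=Ls$ and $\sigma=\lceil a/2d\rceil$, gives
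\[
m(W_{K\tau})\le2e^{-2a}+e^{-(1+c/2d)a}+Ce^{-3a/2}.
\]
Let $\gamma=\min(c/4d,1/4)$. The right side is at most $e^{-(1+\gamma)a}$ once $a\ge a_0$, where $a_0\ge2ds_0$ does not depend on $\ell$ or $\varepsilon$.

Take $\varepsilon\le e^{-a_0}/2$ and $\ell\ge2a_0$. Then $m(W_\ell)\le2\varepsilon\le e^{-a_0}$, and by induction
\[
m(W_{K^j\ell})\le\exp\big(-a_0(1+\gamma)^j\big)\qquad(j\ge0).
\]
The right side drops below $e^{-\ell^3}$ after $O(\log\ell)$ steps.
\end{proof}

Next we find many places where the boundary of the partition meets non-recurrent orbits. Fix $\omega\in\mathcal E$ and $\varphi$, and put $A=\{\varphi=1\}$, so that $0<m(A)<1$. In the rest of this subsection, constants may depend on $\omega$. With $\tau=\tau(\ell)$, let
\[
\mathcal R^\pm=\{x:d(f^{\pm j}x,x)\le10\delta\text{ for some }1\le j\le2\tau+1\}.
\]

\begin{lem}\label{lem:interface}
Let $C_2\ge1$. For every large $\ell$ there are at least $c/\delta$ points $p_i$, pairwise $10\delta$ apart, such that
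\begin{enumerate}
\item[(i)] $m(\mathcal R^+\cap B(p_i,C_2\eta))\le\delta^{1/2}\eta^d$;
\item[(ii)] both $A$ and $M\setminus A$ meet $B(p_i,\eta/C_2)\setminus\mathcal R^-$ in a set of measure at least $\eta^C$.
\end{enumerate}
\end{lem}

\begin{proof}
We use standard properties of the strong unstable foliation of a $C^2$ partially hyperbolic diffeomorphism \cite{BP,PSW}. In a foliation box, the conditional measures of $m$ on plaques have densities bounded above and below. Plaques through points at distance $\rho$ stay within $C\rho^\theta$ of each other, for some $\theta\in(0,1]$. Also, $A$ is invariant under a power of $f$. By Hopf's argument, $1_A$ is almost everywhere constant on almost every plaque.

Put $\rho=\eta^{2/\theta}$. By the Lebesgue density theorem and the connectedness of $M$, for large $\ell$ there is a ball $B(p,\rho)$ of which exactly half the measure lies in $A$. Take a foliation box of fixed size centered at $p$. In a chart, its plaques are graphs over a fixed disc $D_0\subset\R^{\dim E^u}$. Let $p(y)$ be the point above $y$ on the plaque of $p$. We show that $p(y)$ satisfies (i) and (ii) for all $y\in\frac12D_0$ outside a set of measure $o(1)$. The lemma then follows by taking a maximal $10\delta$-separated set of such points.

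The translates of the local unstable manifold of $p$ by vectors of length $O(\eta)$ are $u$-discs. Apply Lemma \ref{lem:thin}(a) with $k=1$ and $y_1(x)=x$, once for each return time. It shows that $\mathcal R^+$ has measure at most $C\tau\delta$ in each translated plaque. By Fubini's theorem, the average of $m(\mathcal R^+\cap B(p(y),C_2\eta))$ over $y$ is at most $C\tau\delta\eta^d$. Since $\tau\le\ell^C$, Markov's inequality gives (i).

For (ii), let $Y$ be the union of the plaques which meet $B(p,\rho)$ and lie almost entirely in $A$. Then $m(Y)\ge c\rho^d$. Let $Y(y)$ be the part of $Y$ above the ball of radius $\eta^2$ around $y$. It lies in $B(p(y),\eta/C_2)$. Its measure is comparable to $m(Y)\eta^{2\dim E^u}$, uniformly in $y\in\frac12D_0$. By \eqref{eq:diam} in the appendix, $\mathcal R^-$ has measure at most $C\tau\delta$ in every plaque. By Fubini's theorem and Markov's inequality,
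\[
m(Y(y)\setminus\mathcal R^-)\ge\tfrac12m(Y(y))\ge\eta^C
\]
for all $y$ outside a set of measure $C\tau\delta$. The same argument applies to $M\setminus A$.
\end{proof}

\begin{prop}\label{prop:WM}
We have $\P(\mathcal E)=0$. Hence $f_\omega$ almost surely satisfies $\mathrm{(WM)}$.
\end{prop}

\begin{proof}
Let $S\subset Z_\ell$ contain each point independently with probability $\delta$. Let $\omega'$ be obtained from $\omega$ by resampling the coordinates $\omega_{\ell,z}$, $z\in S$. Then $\omega'$ has law $\P$. Approximating $\mathcal E$ by an event that depends on finitely many levels, we see that the probability of $\{\omega\in\mathcal E,\ \omega'\notin\mathcal E\}$ tends to $0$ as $\ell\to\infty$. By Fatou's lemma, it is enough to show that
\begin{equation}\label{eq:liminf}
\liminf_{\ell\to\infty}\operatorname{Prob}(\omega'\notin\mathcal E\mid\omega)>0\qquad\text{for every }\omega\in\mathcal E .
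\end{equation}

Fix $\omega\in\mathcal E$. Take the points $p_i$ of Lemma \ref{lem:interface} with $C_2$ large, and choose $z_i\in Z_\ell$ within $\delta$ of $p_i$. The $z_i$ are distinct and there are at least $c/\delta$ of them. So some $z_i$ lies in $S$ with probability bounded away from zero. Condition on the first such index $i$, and write $p=p_i$, $z=z_i$ and $v=\omega'_{\ell,z}$. Then $v$ has density $\chi$. Every other point of $Z_\ell$ lies in $S$ with probability at most $\delta$, independently of $v$.

Let $\Phi$ be as in (R2). For $x\in B(p,\eta/C_2)$ put
\[
\tilde x=\Phi^{-1}\big(\Phi(x)+\eta(v-\omega_{\ell,z})\big).
\]
If no point of $S\setminus\{z\}$ lies within $4\delta$ of $x$, then $f'(x)=f(\tilde x)$ by (R1) and (R2). Let
\[
B'=\big\{\Phi^{-1}\big(\Phi(p)+\eta(\zeta-\omega_{\ell,z})\big):|\zeta|\le1/4\big\}.
\]
For large $C_2$, this set lies in $B(p,C_2\eta)$, and the law of $\tilde x$ has density at least $c\eta^{-d}$ on it. Also $m(B')\ge c\eta^d$.

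By (i), one of the sets $A$ and $M\setminus A$ meets $B'\setminus\mathcal R^+$ in a set $Y$ of measure at least $m(B')/3$. By (ii), the other meets $B(p,\eta/C_2)\setminus\mathcal R^-$ in a set $X$ of measure at least $\eta^C$. Let $X'$ be the random set of $x\in X$ such that $\tilde x\in Y$ and no point of $S\setminus\{z\}$ lies within $4\delta$ of any of the points
\[
f^{-j}x,\quad f^j\tilde x\qquad(0\le j\le2\tau+1).
\]
Each $x\in X$ belongs to $X'$ with probability at least $c(1-C\tau\delta)$, which is bounded below by some $c'>0$. Since $m(X')\le m(X)$, with probability at least $c'/2$ we have
\begin{equation}\label{eq:flux}
m(X')\ge c'm(X)/2\ge c'\eta^C/2 .
\end{equation}

We claim that \eqref{eq:flux} forces $\omega'\notin\mathcal E$ when $\ell$ is large. Suppose that $\omega'\in\mathcal E$. For $x\in X'$, put
\[
x^-=f^{-\tau-1}x,\qquad x^+=f^{\tau+1}\tilde x .
\]
The points $f^{-j}x$ and $f^j\tilde x$, $1\le j\le2\tau+1$, lie outside $O$. Indeed, they avoid the ball around $z$ because $x\notin\mathcal R^-$ and $\tilde x\notin\mathcal R^+$. They avoid the other balls by the definition of $X'$. Hence $x^\pm=f'^{\,\pm(\tau+1)}x$, and for almost every $x\in X'$,
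\[
\varphi'(x^+)=\pi^{2\tau+2}\varphi'(x^-).
\]
On the other hand $\varphi(\tilde x)\ne\varphi(x)$, so
\[
\varphi(x^+)=\pi^{\tau+1}\varphi(\tilde x)\ne\pi^{\tau+1}\varphi(x)=\pi^{2\tau+2}\varphi(x^-).
\]
Thus $\varphi\ne\varphi'$ at $x^-$ or at $x^+$, and that point belongs to $W_\tau$. Both maps $x\mapsto x^\pm$ preserve $m$. By Lemma \ref{lem:rigid}, $m(X')\le2e^{-\ell^3}$. Since $\eta=e^{-\ell^2}$, this contradicts \eqref{eq:flux}. The claim follows, and with it \eqref{eq:liminf}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:v}]
Combine Propositions \ref{prop:HF} and \ref{prop:WM}.
\end{proof}

\section{Proofs of Theorems \ref{thm:two} and \ref{thm:all}}\label{sec:proofs}

\subsection{Correlations between past and future}

Assume (HF) and (WM). Let $\mathcal H$ be the set of functions of mean zero and norm at most one. For $j\in\mathbb Z$ put
\begin{align*}
\mathcal A_j&=\{U^iP_su: u\in\mathcal H,\ s\ge1,\ i\le j-Ls\},\\
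\mathcal B_j&=\{U^iP_su: u\in\mathcal H,\ s\ge1,\ i\ge j+Ls\}.
\end{align*}
In this notation, (HF) implies that for $s\ge s_0$,
\begin{equation}\label{eq:HF2}
|\ip\phi{U^jQ_sU^{-j}\psi}|\le e^{-cs}\qquad(\phi\in\mathcal A_{j-Ls},\ \psi\in\mathcal B_{j+Ls}).
\end{equation}
Let
\[
\varrho_n=\sup\{|\ip\phi\psi|:\phi\in\mathcal A_{j-n},\ \psi\in\mathcal B_j\}.
\]
This number does not depend on $j$, is at most $1$, and is non-increasing in $n$.

\begin{lem}\label{lem:rho}
$\varrho_n\to0$ as $n\to\infty$.
\end{lem}

\begin{proof}
Otherwise there are $a>0$, $\phi_n\in\mathcal A_{-n}$ and $\psi_n\in\mathcal B_n$ with $|\ip{\phi_n}{\psi_n}|\ge2a$. Fix $s\ge s_0$ with $e^{-cs}\le a$. For each $j$, \eqref{eq:HF2} gives $\norm{P_sU^{-j}\psi_n}\ge a$ for all large $n$. Let $\psi\in\mathcal H$ be a weak limit point of $(\psi_n)$. Since $P_s$ is compact, $\norm{P_sU^{-j}\psi}\ge a$ for all $j$. But (WM) implies that $U^{-j}\psi\to0$ weakly along a subsequence, a contradiction.
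\end{proof}

\subsection{Exponential decay of correlations}

\begin{proof}[Proof of Theorem \ref{thm:two}]
Fix a large integer $\sigma_1\ge s_0$, and put
\[
\sigma_k=2^{k-1}\sigma_1,\qquad j_k=-4L\sigma_k,\qquad S_k=U^{j_k}P_{\sigma_k}^2U^{-j_k}.
\]
Let $n\ge5L\sigma_1$, and let $\bar k$ be the largest $k$ with $5L\sigma_k\le n$. Take $\phi\in\mathcal A_{-n}$ and $\psi\in\mathcal B_0$. Define $\psi_1=\psi$ and $\psi_{k+1}=(1-S_k)\psi_k$. Since $0\le S_k\le1$, all $\psi_k$ lie in $\mathcal H$. We have
\begin{equation}\label{eq:expand}
\ip\phi\psi=\sum_{k=1}^{\bar k}\ip{S_k\phi}{\psi_k}+\ip\phi{\psi_{\bar k+1}}.
\end{equation}

The function $\psi_k=\psi-\sum_{i<k}S_i\psi_i$ is a sum of $k$ elements of $\mathcal B_{-3L\sigma_k}$, because $S_i\psi_i\in\mathcal B_{-5L\sigma_i}$. So \eqref{eq:HF2}, with $j=j_k$ and $s=\sigma_k$, gives
\begin{equation}\label{eq:psi}
|\ip{\phi'}{\psi_{k+1}}|\le ke^{-c\sigma_k}\qquad(\phi'\in\mathcal A_{-5L\sigma_k}).
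\end{equation}
This bounds the last term of \eqref{eq:expand}.

Next, $S_k\phi=U^{j_k}P_{\sigma_k}u$ with $u=P_{\sigma_k}U^{-j_k}\phi$. For $v\in\mathcal H$ we have
\[
\ip uv=\ip\phi{U^{j_k}P_{\sigma_k}v},\qquad U^{j_k}P_{\sigma_k}v\in\mathcal B_{-5L\sigma_k}.
\]
Hence $\norm u\le\varrho_{n-5L\sigma_k}$, and
\[
S_k\phi\in\varrho_{n-5L\sigma_k}\,\mathcal A_{-3L\sigma_k}.
\]
For $k=1$ we bound the pairing with $\psi$ by the definition of $\varrho$. For $k\ge2$ we have $3\sigma_k\ge5\sigma_{k-1}$, so \eqref{eq:psi} applies with $k-1$ in place of $k$. Taking the supremum in \eqref{eq:expand}, we obtain
\begin{equation}\label{eq:renewal}
\varrho_n\le\sum_{k=1}^{\bar k}\gamma_k\,\varrho_{n-5L\sigma_k}+\bar ke^{-c\sigma_{\bar k}},
\end{equation}
where $\gamma_1=\varrho_{3L\sigma_1}$ and $\gamma_k=(k-1)e^{-c\sigma_k/2}$ for $k\ge2$.

By Lemma \ref{lem:rho}, we may fix $\sigma_1$ so that $\sum_k\gamma_k\le1/4$. By dominated convergence, $\sum_k\gamma_ke^{5L\beta\sigma_k}\le1/2$ for small $\beta>0$. Since $n<10L\sigma_{\bar k}$, the last term of \eqref{eq:renewal} is at most $Ce^{-\beta n}$ for small $\beta$. Induction on $n$ now gives $\varrho_n\le C'e^{-\beta n}$.

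Finally, let $u,v\in C^\alpha$ have mean zero, and put $s=\lfloor n/4L\rfloor$. Then
\[
|\ip{P_su}{U^nP_sv}|\le\varrho_{n-2Ls}\norm u\norm v,\qquad\norm{u-P_su}\le Ce^{-\alpha s}\norm u_{C^\alpha},
\]
and the second bound also holds for $v$. This proves \eqref{eq:mix} for $q=2$.
\end{proof}

\subsection{Mixing of all orders}

\begin{proof}[Proof of Theorem \ref{thm:all}]
Let the $u_i$ be real with $\norm{u_i}_{C^b}\le1$, let $F,G$ be as in \eqref{eq:FG}, and put $\Delta=n_q-n_1$. We prove by induction on $q$ that for every $K$ there are $C,\beta>0$ with
\begin{equation}\label{eq:split}
\Big|\int FG-\int F\int G\Big|\le Ce^{-\beta\Delta}\qquad\text{whenever }n_{p+1}-n_p\ge\Delta/K .
\end{equation}
For $q=2$ this is Theorem \ref{thm:two}. Let $q\ge3$. We may assume that $\Delta$ is large.

Suppose first that $p\ge2$. Put $s=\lfloor\varepsilon\Delta\rfloor$ with $\varepsilon<1/K$ small. By (MF),
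\[
\int FG=\ip F{U^{n_p}P_s^2U^{-n_p}G}+O(e^{-cs}).
\]
Let $k_x$ be the kernel of $P_s^2$ at $x$. It has integral $1$ and $C^b$ norm $O(e^{(d+b)s})$, and
\[
(P_s^2U^{-n_p}G)(x)=\int k_x\circ f^{n_p}\cdot G\,dm .
\]
This is a correlation of $q-p+1<q$ functions whose first gap is at least $\Delta/K$. By induction it equals $\int G+O(e^{(d+b)s-\beta\Delta/K})$, uniformly in $x$. For small $\varepsilon$ we get \eqref{eq:split}. This settles the case $p\ge2$ for every $K$.

Now let $p=1$, and fix a small $\varepsilon'>0$. If $n_q-n_2\le\varepsilon'\Delta$, then $G\circ f^{-n_2}$ has Lipschitz norm at most $Ce^{C\varepsilon'\Delta}$, and Theorem \ref{thm:two} gives \eqref{eq:split}. Otherwise $n_{p'+1}-n_{p'}\ge\varepsilon'\Delta/q$ for some $p'\ge2$. Split $G=G'G''$ at this gap. Up to errors exponentially small in $\Delta$,
\[
\int FG'G''\approx\int FG'\int G''\approx\int F\int G'\int G''\approx\int F\int G .
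\]
The first step is the case already proved, and the other two use the induction hypothesis. This proves \eqref{eq:split}.

Splitting repeatedly at the largest gap gives \eqref{eq:mix} with $C^b$ norms. For $u_i\in C^\alpha$, apply this to $P_su_i$, with $s$ a small multiple of the smallest gap. The bounds $\sup|u-P_su|\le Ce^{-\alpha s}\norm u_{C^\alpha}$ and $\norm{P_su}_{C^b}\le Ce^{bs}\sup|u|$ then give \eqref{eq:mix} as stated.
\end{proof}

\appendix

\section{The recurrence estimate}\label{app}

We recall the usual geometry of unstable discs. If $\mathcal U$ is small, there are $\lambda>1$ and a narrow cone field around $E^u$ which every map in $\mathcal U$ preserves and expands by at least $\lambda$. Fix a small $\theta>0$ and a large $H$. A $u$-disc is an immersed disc of dimension $\dim E^u$, tangent to these cones, whose tangent spaces are locally $\theta$-H\"older with constant $H$.

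Maps in $\mathcal U$ send $u$-discs to $u$-discs. Their compositions have uniformly bounded volume distortion on the preimage of any intrinsic ball of bounded radius. These facts are proved in \cite[Section 2]{ABV} from one-step estimates, which hold uniformly on $\mathcal U$ and hence for arbitrary sequences in $\mathcal U$.

Take $\rho_0\le1/2$ so small that intrinsic balls of radius $4\rho_0$ in a $u$-disc are embedded and nearly flat. We require that on such a ball the intrinsic distance is at most $\lambda^{1/2}$ times the distance in $M$.

\begin{proof}[Proof of Lemma \ref{lem:thin}]
Take $L_0\ge1/\log\lambda$, so that $\lambda^{-(\tau_{j+1}-\tau_j)}\le\delta$. Let $D$ be a $u$-disc. An \emph{$n$-ball} is the preimage in $D$ of an intrinsic ball of radius $\rho_0$ in the $n$-th image of $D$.

Suppose that $x,x'$ lie in one $\tau_j$-ball and that both satisfy $d(x_{\tau_j},y_j(x))\le14\delta$. Since $y_j$ is constant or is an earlier point of the orbit,
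\[
d(x_{\tau_j},x'_{\tau_j})\le28\delta+\lambda^{-1/2}d(x_{\tau_j},x'_{\tau_j}),
\]
and therefore
\begin{equation}\label{eq:diam}
d(x_{\tau_j},x'_{\tau_j})\le C\delta .
\end{equation}
By bounded distortion, such points occupy at most a fraction $C\delta$ of any $\tau_j$-ball.

Let $D'\subset D$ have distance at least $10\rho_0\lambda^{-\tau_1}$ from $\partial D$. Define sets $E_k,\dots,E_0$ as follows. Put $E_k=E\cap D'$. Given $E_j$, choose a maximal subset whose image at time $\tau_j$ is intrinsically $\rho_0$-separated. Let $E_{j-1}$ be the union of the $\tau_j$-balls centered at its points. These balls cover $E_j$ and have bounded overlap. At time $0$ their radii add up to at most $2\rho_0\lambda^{-\tau_1}$, so all the sets $E_j$ stay inside $D$.

A point of $E_j$ is reached from a point of $E$ by successive moves inside balls of orders $\tau_k,\dots,\tau_{j+1}$. At times up to $\tau_j$, these moves have total length at most $\rho_0(\delta+\delta^2+\cdots)\le\delta$. Hence $d(x_{\tau_j},y_j(x))\le14\delta$ on $E_j$. It follows that $|E_j|\le C\delta|E_{j-1}|$, and so
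\begin{equation}\label{eq:disc}
|E\cap D'|\le(C\delta)^k|D| .
\end{equation}
This contains (a).

For (b), let $B$ be a ball of radius $C\varepsilon_0e^{-s}$. In a chart, cover it by a cylinder of comparable size, foliated by parallel flat $u$-discs. If $L_0$ is large and $\tau_1\ge L_0s$, then $10\rho_0\lambda^{-\tau_1}$ is smaller than the radius of $B$. So \eqref{eq:disc} applies on each disc, and Fubini's theorem gives $m(E\cap B)\le(C\delta)^km(B)$. By (P2), $\sup P_s1_E\le(C\delta)^k$. Since $P_s$ is a self-adjoint Markov operator,
\[
\norm{1_EP_su}^2\le\int1_E\,P_s(|u|^2)\,dm=\int|u|^2P_s1_E\,dm\le(C\delta)^k\norm u^2 .
\]
For sequences of inverse maps, repeat the argument with $E^s$ in place of $E^u$.
\end{proof}

\end{document}
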